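\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\pto}{\rightsquigarrow}

\begin{document}
\title[Cylindrical KdV equation]{Modified scattering for the cylindrical KdV
equation with arbitrary square integrable initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real $L^2$ solution of the cylindrical KdV equation behaves
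for large times like a solution of the linearized equation, up to an explicit
slowly varying phase. No smallness, smoothness or weighted decay is assumed. The
scattering state is read off from a half-line Dirac system with the same
spectral measure as the Stark operator of the initial profile, and every real
$L^2$ function occurs as a scattering state. As consequences, we determine
exactly when the phase can be dropped and show that no solitary wave survives
in an $L^2$ solution.
\end{abstract}
\maketitle

\section{Introduction}

This paper describes the large time behavior of real solutions to the
cylindrical Korteweg-de Vries (cKdV) equation
\begin{equation}
\begin{cases}
\partial_t u+\dfrac{u}{2t}+\dfrac1{12}\left(\partial_x^3u-6u\partial_xu\right)=0,
\quad x\in\R,\ t\geq1,\\
u(x,1)=u_0(x).
\end{cases}
\label{cKdV}
\end{equation}
(The factor $1/12$ only fixes the unit of time.) It is the basic model for
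outgoing long ring waves in shallow water and in plasma \cite{Johnson},
\cite{MV}. The function $v=t^{1/2}u$ solves
\begin{equation}
\partial_tv+\tfrac1{12}\partial_x^3v=\tfrac14t^{-1/2}\partial_x(v^2).
\label{v eq}
\end{equation}
Its $L^2$ norm is conserved and is also invariant under the symmetry
$v\mapsto\lambda^{1/2}v(\lambda x,\lambda^3t)$ of (\ref{v eq}). Thus the problem
is $L^2$-critical. In particular, the decay of the factor $t^{-1/2}$ does not
make the nonlinearity small: a pulse $u$ of height $t^{-2/3}$ and width
$t^{1/3}$ is equally nonlinear at all times and carries a fixed share of the
conserved norm. Such pulses, known as cylindrical solitons, are seen in
numerical simulations (see \cite{HRS}, \cite{MV}). The known explicit solitary
waves are not square integrable \cite{HPS}, but this does not decide whether
an $L^2$ solution can contain such a pulse forever.

Calogero-Degasperis \cite{CD} integrated (\ref{cKdV}) in 1978 by the inverse
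spectral transform for a perturbed Stark operator. Large time asymptotics were
first studied by Santini \cite{Santini}. The most complete results known to us
are those of Its-Sukhanov, who recast the inverse problem as a Riemann-Hilbert
problem \cite{IS16}, computed the asymptotics using a priori information about
the solution \cite{IS20}, and recently removed the need for such information by
nonlinear steepest descent \cite{IS25}. Special families of solutions related to
the Airy point process are treated in \cite{CGRT}. The transform underlying
\cite{CD}, \cite{IS16}--\cite{IS25}, \cite{Santini} is set up for smooth and
sufficiently rapidly decaying data, and we claim no priority in that class. In
the critical space $L^2$ we are not aware of any asymptotic result, even for
small data.

We solve the problem in all of $L^2$. Let $S(t)=\exp(-t\partial_x^3/12)$ and let
$R(\theta)$ be the Fourier multiplier $e^{\ii\theta\operatorname{sgn}k}$. We show
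that for every real $u_0\in L^2$ there is $v_+\in L^2$ such that
\begin{equation}
\lim_{t\to\infty}\left\Vert t^{1/2}u(\cdot,t)-R(\theta(t))S(t)v_+\right\Vert_{L^2}=0,
\qquad\theta(t)=\int_{-t}^{-1}\frac{u_0(x)}{\sqrt{|x|}}\dd x
\label{main formula}
\end{equation}
(see Theorem \ref{main thm}, which also identifies $v_+$ in spectral terms). The
map $u_0\mapsto v_+$ is continuous, norm preserving and onto (Theorem
\ref{thm on W}). The phase $\theta$ is of the type introduced by Dollard
\cite{Dollard} in long-range scattering. It is asymptotically constant for
rapidly decaying data but cannot be dropped for generic $L^2$ data (Corollary
\ref{cor on phase}). There is no soliton term in (\ref{main formula}): however
large it is, a cylindrical soliton inside an $L^2$ solution is a transient
(Corollary \ref{cor on solitons}).

The proof rests on the observation that as $t\to\infty$ the Lax operator turns
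into a Dirac system on the half-line of the variable $p=\sqrt{-x/t}$. The
coefficient of that system is essentially the Fourier transform of a weak limit
of $S(-t)v(t)$, and its spectral measure is the conserved one. The real issue is
to show that no part of the norm is lost in the weak limit. To this end we build
a second family of solutions with the same limiting Dirac system, run them back
to $t=1$, and invoke a uniqueness theorem of Borg-Marchenko type. Neither a
Riemann-Hilbert problem nor a global space-time estimate is used.

Several ingredients are borrowed. Carrying spectral information over to rough
solutions by combining Schwartz approximation, well-posedness and continuity of
the spectral data is the device used for KdV by Rybkin \cite{Rybkin}. Our
uniqueness proof follows Bennewitz \cite{Bennewitz}, in the setting of singular
Weyl functions \cite{GZ}, \cite{KST}. Pr\"ufer type variables for Stark operators
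are standard (see e.g. \cite{CK}), and so is the use of a conserved norm to
upgrade weak limits in scattering theory (see e.g. \cite{HT}). For large data
scattering in other $L^2$-critical problems, obtained by different methods, we
refer to Dodson \cite{Dodson} and Nachman-Regev-Tataru \cite{NRT}. A time
dependent phase also appears in the recent $L^2$ theory of the Benjamin-Ono
equation \cite{BO}.

Here is the plan of the paper. Section \ref{notation} fixes notation. Section
\ref{sect canonical} introduces the limiting Dirac systems, and Section
\ref{sect Stark} treats Stark operators with $L^2$ potentials. In Section
\ref{sect flow} we follow the spectral data along the flow, and in Section
\ref{sect limit} we pass to the limit $t\to\infty$ in the Lax operator. The main
theorems are proven in Section \ref{sect scattering} and their consequences in
Section \ref{sect spread}. The Appendix contains the proof of an ODE lemma.

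\section{Notations\label{notation}}

We use the following conventions.

\begin{itemize}
\item $L^2$ is the space of real square integrable functions on $\R$, with norm
$\Vert\cdot\Vert$ and inner product $\langle\cdot,\cdot\rangle$. The symbol $\wto$
means weak convergence, and $\widehat f(k)=\int e^{-\ii kx}f(x)\dd x$.

\item $\mathcal A$ is the complex space $L^2((0,\infty),p\dd p)$. For $f\in L^2$ we set
\[
a_f(p)=e^{\ii\pi/4}(2\pi p)^{-1/2}\widehat f(2p).
\]
The map $f\mapsto a_f$ is a real linear bijection of $L^2$ onto $\mathcal A$, and
\begin{equation}
\langle f,g\rangle=4\re\int_0^\infty a_f\overline{a_g}\,p\dd p,\qquad
a_{R(\theta)f}=e^{\ii\theta}a_f.
\label{a_f}
\end{equation}

\item $M$ is a bound for the $L^2$ norms of the potentials at hand. Unless stated
otherwise, the constants in $\lesssim$ and $O(\cdot)$ and the constants $C$
depend only on $M$.

\item Measures are positive and locally finite on $\R$. For nonzero measures we
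write $\mu\sim\nu$ if $\mu=c\nu$ with $c>0$, and $\mu_n\pto\mu$ if
$c_n\mu_n\to\mu$ vaguely for some $c_n>0$. If $\mu_n\pto\mu$ and $\mu_n\pto\nu$
then $\mu\sim\nu$.

\item (W) refers to the following consequence of the Gronwall and
Arzel\`a-Ascoli theorems. If the coefficients of a first order linear system
converge weakly in $L^2$ on a compact interval and the initial values converge,
then the solutions converge uniformly on that interval.
\end{itemize}

\section{Canonical systems and Dirac systems\label{sect canonical}}

A Herglotz function $F$ is analytic in the upper half plane $\C^+$ and has
$\im F\geq0$ there. It obeys $|F(z)|\leq C_F(1+|z|^2)/\im z$. Its measure is given
by Stieltjes inversion and determines $F$ up to a term $r+lz$ with $r\in\R$,
$l\geq0$. Pointwise convergence of Herglotz functions implies vague convergence
of their measures.

A Hamiltonian is a real, locally integrable $2\times2$ matrix function $H\geq0$ on
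$[0,\infty)$ with $H\neq0$ a.e., $H_{22}\not\equiv0$ and
$\int_0^\infty\operatorname{tr}H=\infty$. The Weyl function $m$ of the canonical system
\begin{equation}
Jc'=zHc,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\label{canonical}
\end{equation}
is defined by requiring $\int_0^\infty c^\ast Hc<\infty$ for the solution with
$c(0)=(1,m(z))^T$. It is a Herglotz function. We need two facts from de Branges'
theory (\cite{dB}; see \cite[Section 2]{EKT} for this formulation).

\begin{itemize}
\item[(B1)] Every Herglotz function is the Weyl function of a Hamiltonian. Two
Hamiltonians have the same Weyl function if and only if
$H_1=\eta'\,H_2\circ\eta$ for a locally absolutely continuous bijection $\eta$ of
$[0,\infty)$.

\item[(B2)] If $\int_0^pH_n\to\int_0^pH$ locally uniformly in $p$, then $m_n\to m$
on $\C^+$.
\end{itemize}

Given $a\in\mathcal A$, consider the Dirac system
\begin{equation}
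Y_-'=-\ii zY_-+\ii aY_+,\qquad Y_+'=\ii zY_+-\ii\overline aY_-,\qquad p>0.
\label{Dirac}
\end{equation}
Since $a$ need not be integrable at $0$, we specify the boundary condition
through a solution at $z=0$. For $\beta\in\R$ let $N_1,N_2$ solve
\begin{equation}
N'=\ii a\overline N,\qquad N_1(1)=-\ii e^{\ii\beta},\quad N_2(1)=e^{\ii\beta}.
\label{N}
\end{equation}
Then $\im(\overline{N_1}N_2)=1$, and
$|N_j(p)|\leq\exp(\Vert a\Vert_{\mathcal A}|\log p|^{1/2})$ by the Cauchy-Schwarz
inequality. Hence
\[
H_{a,\beta}=\left(\re N_j\overline{N_k}\right)_{j,k=1,2}
\]
is integrable near $0$ and is a Hamiltonian with $\det H_{a,\beta}=1$. We denote
by $\nu_{a,\beta}$ the measure of its Weyl function and call it the spectral
measure of $(a,\beta)$. A direct computation shows that
\[
Y_-=c_1N_1+c_2N_2,\qquad Y_+=c_1\overline{N_1}+c_2\overline{N_2}
\]
solve (\ref{Dirac}) if $c$ solves (\ref{canonical}) with $H=H_{a,\beta}$. Let
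$Y_{a,\beta}(p,z)$ be the component $Y_-$ corresponding to $c(0)=(0,1)^T$. For this
solution $|Y_-|^2-|Y_+|^2$ is a constant multiple of $\im(c_1\overline{c_2})$, so it
vanishes at $p=0$, and its derivative is $2\im z\,(|Y_-|^2+|Y_+|^2)$. Therefore
\begin{equation}
Y_{a,\beta}(p,z)\neq0\quad\text{for }p>0,\ \im z\geq0,
\label{Y nonzero}
\end{equation}
and we may define the unimodular function
\[
\Delta_{a,\beta}(p)=Y_{a,\beta}(p,\ii)\big/\overline{Y_{a,\beta}(p,\ii)}.
\]
Both $\nu_{a,\beta}$ and $\Delta_{a,\beta}(p)$ are $\pi$-periodic and continuous in
$\beta$ (the former vaguely, by (B2)). The rotation
\begin{equation}
(a,\beta)\mapsto(e^{2\ii\alpha}a,\beta+\alpha),\qquad\alpha\in\R,
\label{rotation}
\end{equation}
multiplies $N_1,N_2$ by $e^{\ii\alpha}$. Thus it preserves $\nu_{a,\beta}$ and
multiplies $\Delta_{a,\beta}$ by $e^{2\ii\alpha}$.

\begin{lemma}
\label{lemma Dirac}We have $\nu_{a,\beta}\neq0$. If
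$\nu_{a,\beta}\sim\nu_{\widetilde a,\widetilde\beta}$, then the two pairs, regarded
as elements of $\mathcal A\times\R/\pi\mathbb Z$, differ by a rotation
(\ref{rotation}).
\end{lemma}

\begin{proof}
A real constant is the Weyl function of a constant Hamiltonian of rank one. A
Herglotz function with a linear term $lz$, $l>0$, is the Weyl function of a
Hamiltonian equal to $\operatorname{diag}(1,0)$ on $(0,l)$. Since
$\det H_{a,\beta}=1$, (B1) excludes both cases. So $\nu_{a,\beta}\neq0$, and
proportionality of the measures gives $\widetilde m=s^2m+r$ with $s>0$, $r\in\R$.
This is the Weyl function of $T^TH_{a,\beta}T$, where
\[
T=\begin{pmatrix}s&0\\-r/s&1/s\end{pmatrix}.
\]
In (B1) the determinants force $\eta'=1$, so
$H_{\widetilde a,\widetilde\beta}=T^TH_{a,\beta}T$. The pairs
$(\widetilde N_1,\widetilde N_2)$ and $(N_1,N_2)T$ of vectors in $\C=\R^2$ then have
the same Gram matrix and orientation. Hence
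\[
(\widetilde N_1,\widetilde N_2)=e^{\ii\alpha(p)}(N_1,N_2)T
\]
with a real, locally absolutely continuous $\alpha$. By (\ref{N}), for a.e. $p$ the
real linear map
$\zeta\mapsto\alpha'\zeta+(a-e^{-2\ii\alpha}\widetilde a)\overline\zeta$ vanishes on
two independent vectors. So $\alpha$ is constant and
$\widetilde a=e^{2\ii\alpha}a$. Finally, $\widetilde N_2=e^{\ii\alpha}N_2/s$ gives
$\widetilde\beta=\beta+\alpha$ modulo $\pi$.
\end{proof}

\section{Stark operators with square integrable potentials\label{sect Stark}}

For $v\in L^2$ and $t\geq1$ put
\[
\LL_{v,t}=-t\partial_x^2+x+t^{1/2}v(x).
\]
The change of variables
\begin{equation}
y=t^{-1/3}x,\qquad q(y)=t^{1/6}v(t^{1/3}y),\qquad\Vert q\Vert=\Vert v\Vert,
\label{scaling}
\end{equation}
turns it into $t^{1/3}\LL_{q,1}$. The operator $\LL_{0,1}$ is diagonalized by the
bounded functions $\Ai(x-\lambda)$, so $q(\LL_{0,1}-\ii)^{-1}$ is Hilbert-Schmidt.
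Thus $\LL_{v,t}$ is essentially self-adjoint on $C_c^\infty$ and both endpoints are
limit point.

Jost solutions need not exist for $L^2$ potentials. As a substitute, we call a
solution $\psi(x,z)$ of $\LL_{q,1}\psi=z\psi$ \emph{normalized} if it is real
entire in $z$, is nontrivial and square integrable at $+\infty$ for each $z$, and
\begin{equation}
\lim_{x\to+\infty}\frac{\psi(x,z)}{\Ai(x-z)}\cdot\frac{\Ai(x)}{\psi(x,0)}=1.
\label{normalization}
\end{equation}
Such a solution is unique up to a nonzero real constant. The next lemma is proven
in the Appendix.

\begin{lemma}
\label{lemma psi}Every $q\in L^2$ has a normalized solution. Moreover:

\emph{(a)} If $q_n\wto q$, then for a suitable choice of the constants
$(\psi_n,\partial_x\psi_n)\to(\psi,\partial_x\psi)$ locally uniformly on
$\R\times\C$.

\emph{(b)} For fixed $x$ one has
$\left|\log(|\psi|+|\partial_x\psi|)\right|\leq C_{\psi,x}(1+|z|^2)$ on $\C$.

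\emph{(c)} For fixed $x$, as $z\to\infty$ along a nonreal ray,
\[
\log\left|\frac{\psi(x,z)}{\Ai(x-z)}\right|=o(\log|z|),\qquad
\frac{\partial_x\psi(x,z)}{\psi(x,z)}=-\sqrt{-z}\,(1+o(1)).
\]
\end{lemma}

Write $\Psi(z)=(\psi,\partial_x\psi)(0,z)$. By (a) and weak compactness of balls,
$|\Psi(z)|\lesssim|\Psi(0)|$ for $|z|\leq1$. The Schwarz lemma then gives
\begin{equation}
|\Psi(z)-\Psi(0)|\lesssim|z|\,|\Psi(0)|,\qquad|z|\leq1,\ \Vert q\Vert\leq M.
\label{Schwarz}
\end{equation}
By a normalized solution for $\LL_{v,t}$ we mean $\psi(t^{-1/3}x,t^{-1/3}z)$, where
$\psi$ is normalized for the potential $q$ in (\ref{scaling}). We denote it again
by $\psi$. For $z\in\C^+$ it has no zeros in $x$, and $m_+=\partial_x\psi/\psi$ is a
Herglotz function of $z$.

We now recall singular Weyl theory \cite{GZ}, \cite[Sections 2--4]{KST}. Put
$W(f,g)=t(f\partial_xg-g\partial_xf)$. There are a real entire solution $\chi$ with
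$W(\psi,\chi)=1$ and a function $\mathcal M$, analytic on $\C\setminus\R$, such that
$\psi_-=\chi+\mathcal M\psi$ is square integrable at $-\infty$. Stieltjes inversion
of $\mathcal M$ defines a measure $\mu_{v,t}$ for which
$f\mapsto\int f\psi(\cdot,\lambda)$ is unitary onto $L^2(\mu_{v,t})$. In particular,
$\mu_{v,t}\neq0$. This measure determines $\mathcal M$ up to an entire function
\cite[Theorem 4.1]{KST}. Like $\psi^2$, it is defined up to a positive factor. If
$\ell(f)$ is a real linear combination of $f(x)$ and $\partial_xf(x)$ at a fixed
point, then
\begin{equation}
G_\ell=\frac{\ell(\psi)\ell(\psi_-)}{W(\psi,\psi_-)}\quad
\text{is a Herglotz function with measure }\ell(\psi)^2\mu_{v,t}.
\label{G}
\end{equation}
Indeed, $G_\ell$ is a value of the quadratic form of the Weyl matrix, and it
differs from $\ell(\psi)^2\mathcal M$ by a real entire function.

\begin{proposition}
\label{prop continuity}If $v_n\wto v$ and $t$ is fixed, then
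$\mu_{v_n,t}\pto\mu_{v,t}$.
\end{proposition}

\begin{proof}
By (W), the Weyl disks of any interval $[-b,0]$ converge. The limiting disks
shrink to a point as $b\to\infty$, so the logarithmic derivatives of $\psi_{-,n}$ at
$x=0$ converge to that of $\psi_-$ for $z\in\C^+$. Together with Lemma
\ref{lemma psi}(a), this gives convergence of $G_\ell$ for $\ell(f)=f(0)$ and for
$\ell(f)=\partial_xf(0)$. By (\ref{G}), the measures
$(\psi_n^2+(\partial_x\psi_n)^2)(0,\cdot)\mu_{v_n,t}$ converge vaguely to the
corresponding measure for $v$. The weights converge locally uniformly to a
positive continuous function, and we may divide by them.
\end{proof}

\begin{proposition}
\label{prop uniqueness}If $q_1,q_2\in L^2$ and $\mu_{q_1,1}\sim\mu_{q_2,1}$, then
$q_1=q_2$.
\end{proposition}

\begin{proof}
Rescale $\psi_2$ so that the measures are equal. Then $\mathcal M_2-\mathcal M_1$ is
entire, and for fixed $x$ so is
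\[
F(z)=\psi_1\psi_{-,2}-\psi_{-,1}\psi_2
=\psi_1\chi_2-\chi_1\psi_2+(\mathcal M_2-\mathcal M_1)\psi_1\psi_2.
\]
Off the real line,
\[
F=G_2\frac{\psi_1}{\psi_2}-G_1\frac{\psi_2}{\psi_1},\qquad
G_j=\psi_j\psi_{-,j}=\frac1{m_{-,j}-m_{+,j}},
\]
where $m_{-,j}=\partial_x\psi_{-,j}/\psi_{-,j}$. The imaginary parts of $m_{\pm,j}$
have opposite signs, so $|G_j|\leq|\im m_{+,j}|^{-1}$. By Lemma \ref{lemma psi}(c),
$|F|\leq|z|^{-1/2+o(1)}$ along each nonreal ray.

Next, $|\psi_j|=(|\psi_j|+|\partial_x\psi_j|)/(1+|m_{+,j}|)$. Lemma
\ref{lemma psi}(b) and the Herglotz bounds for $G_j$ and $m_{+,j}$ yield
\[
\log|F(z)|\leq\operatorname{const}\cdot(1+|z|^2)+2\log^+|\im z|^{-1}.
\]
Averaging the subharmonic function $\log|F|$ over unit disks shows that $F$ has
order at most $2$. Apply the Phragm\'en-Lindel\"of theorem in sectors of opening
less than $\pi/2$ bounded by nonreal rays. It follows that $F$ is bounded, and
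hence $F=0$.

Thus $\psi_{-,1}/\psi_1=\psi_{-,2}/\psi_2$ for all $x$ and $z\in\C^+$.
Differentiation in $x$ gives $\psi_1^2=\psi_2^2$, and so $q_1=q_2$.
\end{proof}

On the half-line $x<0$ we use the variables
\begin{equation}
p=\sqrt{-x/t},\qquad\Theta=\tfrac23tp^3,\qquad d(p)=t^{1/2}v(-tp^2),
\label{p}
\end{equation}
for which
\begin{equation}
\int_0^\infty2p\,d^2\dd p=\int_{-\infty}^0v^2\dd x,\qquad
2\int_P^Qd\dd p=\int_{-tQ^2}^{-tP^2}\frac{v(x)}{\sqrt{|x|}}\dd x.
\label{d}
\end{equation}
For a solution of $\LL_{v,t}f=zf$ with $z=0$ or $z=\ii$ we set
\[
\kappa=\sqrt{p^2+z/t},\qquad Z_\pm=\kappa^{1/2}f\pm\ii\kappa^{-1/2}\partial_xf,\qquad
E[f]=e^{2\ii t\kappa^3/3}Z_-,
\]
with principal roots. From now on a prime on a function of $p$ means
$\partial_p=-2tp\,\partial_x$. The equation for $f$ becomes
\begin{equation}
Z_\pm'=\pm2\ii tp\kappa Z_\pm+\frac{p}{2\kappa^2}Z_\mp\mp\frac{\ii p}{\kappa}\,d\,(Z_++Z_-),
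\label{Z}
\end{equation}
and $(2t\kappa^3/3)'=2tp\kappa$.

\begin{lemma}
\label{lemma Gamma}The function $E=E[\psi(\cdot,\ii)]$ has no zeros for $p\geq1$.
If $\Gamma_{v,t}=E/\overline E$, then for $1\leq P\leq Q$, uniformly in $t\geq1$,
\begin{equation}
\left|\Gamma_{v,t}(Q)-\Gamma_{v,t}(P)
\exp\left(\ii\int_{-tQ^2}^{-tP^2}\frac{v(x)}{\sqrt{|x|}}\dd x\right)\right|
\lesssim P^{-1/2}.
\label{Gamma est}
\end{equation}
\end{lemma}

\begin{proof}
For $p\geq1$ we have $0<\arg\kappa\leq\pi/8$ and $p\leq|\kappa|\leq2^{1/4}p$. Since
$\re(\kappa-\ii m_+)\geq\re\kappa$, the function $Z_-$ has no zeros and
\[
b=\frac{Z_+}{Z_-}=\frac{2\kappa}{\kappa-\ii m_+}-1
\]
is bounded by an absolute constant. Put $h=|d|+1/p$. By (\ref{d}),
$\Vert h\Vert_{L^2(P,\infty)}\lesssim P^{-1/2}$. From (\ref{Z}) we get
\[
b'=4\ii tp\kappa\,b+O(h),\qquad E'/E=\ii d+O\left(h|b|+hp^{-2}\right).
\]
Here $\re(4\ii tp\kappa)=-2p/\re\kappa\leq-1$. Hence
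\[
|b(p)|\lesssim e^{-p}+\int_1^pe^{s-p}h(s)\dd s,
\]
and $\Vert b\Vert_{L^2(1,\infty)}\lesssim1$. The Cauchy-Schwarz inequality gives
$\int_P^\infty|E'/E-\ii d|\dd p\lesssim P^{-1/2}$, and (\ref{Gamma est}) follows from
(\ref{d}).
\end{proof}

The function $\Gamma_{v,t}$ does not depend on the real constant in $\psi$. By
(\ref{Gamma est}), the limit
\begin{equation}
\Gamma_\ast(q)=\lim_{Q\to\infty}\Gamma_{q,1}(Q)
\exp\left(-\ii\int_{-Q^2}^{-1}\frac{q(x)}{\sqrt{|x|}}\dd x\right)
\label{Gamma star}
\end{equation}
exists uniformly on balls of $L^2$. By Lemma \ref{lemma psi}(a), both
$v\mapsto\Gamma_{v,t}(P)$ and $\Gamma_\ast$ are weakly sequentially continuous.

\section{Spectral data and cKdV solutions\label{sect flow}}

Equation (\ref{v eq}) is globally well-posed in $L^2$ on $0<t<\infty$, in both
directions of time. Indeed, Bourgain's proof for KdV \cite{Bourgain} (see also
\cite{KPV}) applies unchanged, because multiplication by a $C_c^\infty$ function of
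$t$ is bounded on the spaces $X^{s,b}$. The flow maps are continuous and preserve
$\Vert v\Vert$. Persistence of regularity and the usual weighted energy estimates
\cite{Kato} show that they preserve the Schwartz class. By a solution we always
mean the one given by this flow, and we write $v(t)=t^{1/2}u(\cdot,t)$.

Testing (\ref{v eq}) against $\varphi\in C_c^\infty(\R)$ we obtain
\begin{equation}
\left|\int(v(t)-u_0)\varphi\dd x\right|\lesssim
t\Vert\partial_x^3\varphi\Vert+t^{1/2}\Vert\partial_x\varphi\Vert_{L^\infty}.
\label{low}
\end{equation}
For Schwartz solutions, $\varphi$ may be any smooth function that is bounded
together with its derivatives.

\begin{proposition}
\label{prop flow}Let $u_0\in L^2$, $\Vert u_0\Vert\leq M$, and let $\theta$ be as in
(\ref{main formula}). Then $\mu_{v(t),t}\sim\mu_{u_0,1}$ for all $t\geq1$. Moreover,
for $P\geq1$ and $X=tP^2$,
\begin{equation}
\left|\Gamma_{v(t),t}(P)-e^{\ii\theta(X)}\Gamma_\ast(u_0)\right|\lesssim
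P^{-1/2}+\Vert v(t)\Vert_{L^2(-\infty,-X)}+\Vert u_0\Vert_{L^2(-\infty,-X)}.
\label{phase est}
\end{equation}
\end{proposition}

\begin{proof}
By continuity of the flow, Proposition \ref{prop continuity}, and continuity of
$\Gamma_{v,t}(P)$ and $\Gamma_\ast$, it suffices to treat Schwartz data. For these we
use the classical theory \cite{CD}, \cite{IS16}, which in our notation reads as
follows.

Equation (\ref{cKdV}) is the compatibility condition of $\LL_{v(t),t}f=zf$ and
\begin{equation}
\partial_tf=B\partial_xf-\tfrac12(\partial_xB)f,\qquad B=\frac u6-\frac{x-z}{3t}.
\label{Lax}
\end{equation}
For $\im z\geq0$ let $\psi$ and $g$ be the Jost solutions, asymptotic respectively to
\[
t^{1/6}\Ai\left(\frac{x-z}{t^{1/3}}\right),\ x\to+\infty,\qquad
t^{1/6}(\Bi+\ii\Ai)\left(\frac{x-z}{t^{1/3}}\right),\ x\to-\infty.
\]
These two Airy functions satisfy (\ref{Lax}) with $u=0$, and the relative errors
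decay rapidly together with their derivatives. For $f=\psi$ or $f=g$, the
difference of the two sides of (\ref{Lax}) is therefore a solution of the spectral
equation that is $o(|f|)$ at the corresponding end, so it vanishes. Consequently
$\Omega(z)=\psi\partial_xg-g\partial_x\psi$ does not depend on $t$.

The solution $\psi$ is normalized. For real $\lambda$ it is real, while $g$ and
$\overline g$ have a nonzero Wronskian independent of $\lambda$. Hence
$\Omega(\lambda)\neq0$, and (\ref{G}) gives
$\mu_{v(t),t}\sim|\Omega(\lambda)|^{-2}\dd\lambda$. This proves the first claim.

Now let $z=\ii$. By the Airy asymptotics, as $p\to\infty$,
\[
g=\pi^{-1/2}e^{\ii\pi/4}\kappa^{-1/2}e^{2\ii t\kappa^3/3}(1+o(1)),\qquad
\partial_xg=-\ii\kappa g\,(1+o(1)).
\]
Since $Z_+/Z_-$ is bounded, this gives
$\Omega(\ii)=\pi^{-1/2}e^{-\ii\pi/4}\lim_{p\to\infty}E[\psi(\cdot,\ii)]$. Also
$\Omega(\ii)\neq0$ by self-adjointness. Thus
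\[
\Gamma_{v(t),t}(\infty)=\Gamma_{u_0,1}(\infty)=e^{\ii\theta(\infty)}\Gamma_\ast(u_0).
\]
By (\ref{Gamma est}) with $Q\to\infty$, the left-hand side of (\ref{phase est}) is
at most
\[
CP^{-1/2}+\left|\int_{-\infty}^{-X}(v(t)-u_0)|x|^{-1/2}\dd x\right|.
\]
Fix a smooth $0\leq\eta\leq1$ equal to $1$ on $(-\infty,-2]$ and to $0$ on
$[-1,\infty)$. Replacing the weight in the last integral by
$\varphi=|x|^{-1/2}\eta(x/X)$ costs at most the sum of the two tail norms in
(\ref{phase est}). By (\ref{low}), the new integral is
$O(tX^{-3}+t^{1/2}X^{-3/2})=O(P^{-3})$.
\end{proof}

We also record the standard asymptotics of the free flow. In the variables
(\ref{p}), define
\[
(D(t)f)(x)=2t^{-1/2}\re\left(a_f(p)e^{-2\ii\Theta}\right)\ \text{ for }x<0,\qquad
(D(t)f)(x)=0\ \text{ for }x\geq0.
\]
Then
\begin{equation}
\lim_{t\to\infty}\Vert S(t)f-D(t)f\Vert=0,\qquad f\in L^2.
\label{free}
\end{equation}
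For $\widehat f\in C_c^\infty(\R\setminus\{0\})$ this is the stationary phase formula,
the phase $kx+k^3t/12$ being stationary at $k=\pm2p$. The general case follows
from $\Vert D(t)f\Vert\leq\sqrt2\Vert f\Vert$.

\section{The Lax operator at large times\label{sect limit}}

Let $f$ be a nontrivial real solution at $z=0$ and let $N=E[f]$. Then $\kappa=p$ and
$Z_+=\overline{Z_-}$, so (\ref{Z}) reads
\begin{equation}
N'=\ii dN+\left(\frac1{2p}+\ii d\right)e^{2\ii\Theta}\overline N,\qquad
p^{1/2}f=\re\left(e^{-\ii\Theta}N\right).
\label{N eq}
\end{equation}
With $\sigma=\Theta-\arg N$ this means
\begin{equation}
(\log N)'=\ii d+\left(\frac1{2p}+\ii d\right)e^{2\ii\sigma}.
\label{Prufer}
\end{equation}
In particular $\sigma'=2tp^2+O(|d|+1/p)$, so that
\[
\frac{e^{2\ii\sigma}}{p}=\frac{(e^{2\ii\sigma})'}{4\ii tp^3}
+O\left(\frac{|d|+1/p}{tp^3}\right).
\]
Integration by parts and (\ref{d}) give
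\begin{equation}
\left|\int_{p_1}^{p_2}e^{2\ii\sigma}\frac{\mathrm dp}{p}\right|\lesssim\frac1{tp_1^3},
\qquad0<p_1<p_2.
\label{osc}
\end{equation}
By (\ref{Prufer}), (\ref{osc}) and the Cauchy-Schwarz inequality,
\begin{equation}
|N(p)|\lesssim|N(1)|K(p)\quad\text{for }p\geq t^{-1/3},\qquad
K(p):=\exp\left(C|\log p|^{1/2}\right).
\label{K}
\end{equation}
We define the \emph{angle} of $(v,t)$ to be $\arg E[\psi(\cdot,0)](1)$ modulo $\pi$.

\begin{proposition}
\label{prop limit}Let $t_n\to\infty$ and $\Vert v_n\Vert\leq M$. Let $d_n,\Theta_n$ be
given by (\ref{p}), and let $\beta_n$ be the angle of $(v_n,t_n)$. Suppose that
\begin{equation}
d_n\wto0,\qquad d_ne^{2\ii\Theta_n}\wto a\quad\text{in }\mathcal A,\qquad
\beta_n\to\beta.
\label{hyp}
\end{equation}
Then $\mu_{v_n,t_n}\pto\nu_{a,\beta}$, and
$\Gamma_{v_n,t_n}(P)\to\Delta_{a,\beta}(P)$ for every $P\geq1$.
\end{proposition}

\begin{proof}
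We write $t=t_n$, drop $n$ where possible, and take real representatives
$\beta_n\to\beta$. Choose the constant in $\psi$ so that $\phi_2=\psi(\cdot,0)$ has
$E[\phi_2](1)=e^{\ii\beta_n}$. Let $\phi_1$ be the real solution at $z=0$ with
$E[\phi_1](1)=-\ii e^{\ii\beta_n}$. Then
$\phi_2\partial_x\phi_1-\phi_1\partial_x\phi_2=1$. Since $e^{2\ii\Theta_n}$ tends weakly
to zero on compact intervals, (\ref{N eq}), (\ref{hyp}) and (W) show that
\begin{equation}
E[\phi_j]\to N_j\quad\text{locally uniformly on }(0,\infty),
\label{N conv}
\end{equation}
where $N_j$ are defined by (\ref{N}).

For a solution of $\LL_{v_n,t}f=zf$ on $x\leq0$ write
\[
(f,\partial_xf)=c_1(\phi_1,\partial_x\phi_1)+c_2(\phi_2,\partial_x\phi_2).
\]
By variation of constants, $c(p)$ solves (\ref{canonical}) with
\[
H_n=(2p\,\phi_j\phi_k)_{j,k=1,2},\qquad
\int_0^\infty c^\ast H_nc\dd p=t^{-1}\int_{-\infty}^0|f|^2\dd x.
\]
Since $-\infty$ is limit point, $H_n$ is a Hamiltonian. Up to a factor, $\psi_-$
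corresponds to $c(0)=(1,m_n)^T$, where $m_n$ is the Weyl function of $H_n$.

We claim that
\begin{equation}
H_n\wto H_{a,\beta}\quad\text{in }L^2(0,P)\text{ for every }P.
\label{H conv}
\end{equation}
By (\ref{N eq}),
\[
2p\,\phi_j\phi_k=\re\left(E[\phi_j]\overline{E[\phi_k]}\right)
+\re\left(e^{-2\ii\Theta_n}E[\phi_j]E[\phi_k]\right),
\]
so (\ref{N conv}) gives weak convergence away from $p=0$. By (\ref{K}),
$|H_n(p)|\lesssim K(p)^2$ for $p\geq t^{-1/3}$. The interval $0\leq p\leq t^{-1/3}$ is
$-1\leq y\leq0$ in the variable (\ref{scaling}). There the transfer matrices of
$\LL_{q,1}$ at $z=0$ are $O(1)$, and at $y=-1$ we have
$|(\phi_j,\partial_y\phi_j)|=t^{1/6}|E[\phi_j](t^{-1/3})|$. Hence
\begin{equation}
|(\phi_j,\partial_y\phi_j)|\lesssim t^{1/6}K(t^{-1/3}),\qquad-1\leq y\leq0.
\label{inner}
\end{equation}
It follows that $|H_n(p)|\lesssim K(p)^2$ for all $p>0$. As $K^2\in L^2(0,P)$, this
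proves (\ref{H conv}). By (B2), $m_n$ converges to the Weyl function $m$ of
$H_{a,\beta}$.

Next, let $\gamma(z)$ be the value $c(0)$ for $f=\psi(\cdot,z)$, so that
$\gamma(0)=(0,1)^T$. In the variable $y$ the spectral parameter is $t^{-1/3}z$. By
(\ref{Schwarz}) and (\ref{inner}), at $y=0$ and for $|z|\leq t^{1/3}$,
\[
|(\psi,\partial_y\psi)-(\phi_2,\partial_y\phi_2)|\lesssim|z|\,t^{-1/6}K(t^{-1/3}).
\]
The matrix with columns $(\phi_j,\partial_y\phi_j)^T$ has determinant $-t^{1/3}$, so
its inverse is $O(t^{-1/6}K(t^{-1/3}))$. Therefore
\begin{equation}
|\gamma(z)-(0,1)^T|\lesssim|z|\,t^{-1/3}K(t^{-1/3})^2\to0.
\label{gamma}
\end{equation}
Apply (\ref{G}) with $\ell(f)=c_2(0)$. We find that
\[
tG_\ell=\frac{\gamma_2m_n}{\gamma_2-\gamma_1m_n}\to m\quad\text{on }\C^+.
\]
Hence $t_n\gamma_2^2\mu_{v_n,t_n}\to\nu_{a,\beta}$ vaguely. In view of (\ref{gamma}),
this proves the first assertion.

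Finally, let $z=\ii$ and $p=P$. By (\ref{H conv}), (\ref{gamma}) and (W), the vector
$c(P)$ for $\psi(\cdot,\ii)$ converges to the one defining $Y_{a,\beta}(P,\ii)$. By
(\ref{N conv}), the values of $\psi$ and $\partial_x\psi$ at $x=-tP^2$ stay bounded and
\[
e^{\ii\Theta_n}\left(P^{1/2}\psi-\ii P^{-1/2}\partial_x\psi\right)
=c_1E[\phi_1]+c_2E[\phi_2]\to Y_{a,\beta}(P,\ii).
\]
Also $\kappa\to P$ and $2t\kappa^3/3=\Theta_n+\ii P+o(1)$. Thus
$E[\psi(\cdot,\ii)](P)\to e^{-P}Y_{a,\beta}(P,\ii)$, which is nonzero by
(\ref{Y nonzero}). The second assertion follows.
\end{proof}

The limit in Proposition \ref{prop limit} does not register the norm of $v_n$ in
the zone $|x|=o(t_n)$, where solitons would live. That zone only affects the
angle. The next statement exploits this fact: any angle can be produced at an
arbitrarily small cost in norm.

\begin{proposition}
\label{prop recovery}For every $f\in L^2$ and $\beta\in\R$ there is a unique
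$q\in L^2$ with $\mu_{q,1}\sim\nu_{a_f,\beta}$, and
\[
\Vert q\Vert\leq\Vert f\Vert.
\]
\end{proposition}

\begin{proof}
Uniqueness is Proposition \ref{prop uniqueness}. Fix $\Lambda\geq1$ and put $t_n=n$,
$\delta_n=n^{-1/6}$. For $0\leq s\leq1$ define $v_{n,s}$ to be zero for $x\geq0$ and,
for $x<0$, to correspond through (\ref{p}) to
\[
d(p)=
\begin{cases}
0,&p\leq e^{-\Lambda}\delta_n,\\
2\pi s/(\Lambda p),&e^{-\Lambda}\delta_n<p\leq\delta_n,\\
2\re\left(a_f(p)e^{-2\ii\Theta_n}\right),&p>\delta_n.
\end{cases}
\]
By (\ref{d}) and (\ref{free}),
\begin{equation}
\Vert v_{n,s}\Vert^2\leq\Vert D(n)f\Vert^2+8\pi^2/\Lambda
=\Vert f\Vert^2+8\pi^2/\Lambda+o(1).
\label{norm}
\end{equation}

Let $N=E[\psi(\cdot,0)]$. We may take $N$ independent of $s$ for
$p\leq e^{-\Lambda}\delta_n$. On the middle interval $d$ is a constant multiple of
$1/p$. By (\ref{Prufer}) and (\ref{osc}), the increment of $\arg N$ over that
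interval is
\[
2\pi s+O\left(e^{3\Lambda}n^{-1/2}\right).
\]
It is continuous in $s$, so for large $n$ it takes every value modulo $\pi$. The
map $N(\delta_n)\mapsto N(1)$ is a real linear isomorphism of $\C$ independent of
$s$. Hence there is $s_n$ such that $v_n=v_{n,s_n}$ has angle $\beta$ at time $n$.

The middle interval shrinks to $p=0$. By the Riemann-Lebesgue lemma, (\ref{hyp})
holds with $a=a_f$. Thus $\mu_{v_n,n}\pto\nu_{a_f,\beta}$. Now solve (\ref{v eq})
backwards from the value $v_n$ at $t=n$, and let $q_n$ be the value at $t=1$. Then
$\Vert q_n\Vert=\Vert v_n\Vert$, and $\mu_{q_n,1}\sim\mu_{v_n,n}$ by Proposition
\ref{prop flow}. Let $q$ be a weak limit point of $q_n$. By Proposition
\ref{prop continuity} and (\ref{norm}),
\[
\mu_{q,1}\sim\nu_{a_f,\beta},\qquad\Vert q\Vert^2\leq\Vert f\Vert^2+8\pi^2/\Lambda.
\]
By uniqueness, $q$ does not depend on $\Lambda$, and we let $\Lambda\to\infty$.
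\end{proof}

\section{Modified scattering\label{sect scattering}}

We can now prove (\ref{main formula}) and identify the scattering state.

\begin{theorem}
\label{main thm}Let $u_0\in L^2$ and let $u$ be the solution of (\ref{cKdV}). There
is exactly one pair $(a_+,\beta_+)\in\mathcal A\times\R/\pi\mathbb Z$ such that
\begin{equation}
\nu_{a_+,\beta_+}\sim\mu_{u_0,1},\qquad
\lim_{p\to\infty}\Delta_{a_+,\beta_+}(p)=\Gamma_\ast(u_0).
\label{matching}
\end{equation}
Define $v_+\in L^2$ by
\[
\widehat{v_+}(k)=e^{-\ii\pi/4}\sqrt{\pi k}\,a_+(k/2),\qquad k>0.
\]
Then, with $\theta(t)=\int_{-t}^{-1}|x|^{-1/2}u_0(x)\dd x$,
\[
\lim_{t\to\infty}\left\Vert t^{1/2}u(\cdot,t)-R(\theta(t))S(t)v_+\right\Vert=0.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lemma Dirac}, two pairs satisfying the first condition in
(\ref{matching}) differ by a rotation. The second condition then gives
$e^{2\ii\alpha}=1$. So there is at most one such pair.

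For later use we let the data vary. Let $u_{0,n}\to u_0$ in $L^2$ and $t_n\to\infty$.
Let $v_n$ be the value at time $t_n$ of the solution of (\ref{v eq}) with data
$u_{0,n}$, let $\theta_n$ be the phase built from $u_{0,n}$, and put
$f_n=S(-t_n)v_n$. We show that the pair exists and that
\begin{equation}
R(-\theta_n(t_n))f_n\to v_+\quad\text{in }L^2.
\label{joint}
\end{equation}
The theorem is the case $u_{0,n}=u_0$. Since the pair is unique, it is enough to
find a further subsequence of any given subsequence along which this holds. So we
may assume that
\[
f_n\wto f,\qquad\beta_n\to\beta,\qquad e^{\ii\theta_n(t_n)}\to e^{2\ii\alpha},
\]
where $\beta_n$ is the angle of $(v_n,t_n)$.

\emph{Step 1: the weak limit.} We check (\ref{hyp}) with $a=a_f$. For $g\in L^2$,
(\ref{free}) gives
\[
4\re\int_0^\infty d_ne^{2\ii\Theta_n}\overline{a_g}\,p\dd p
=\langle v_n,D(t_n)g\rangle=\langle f_n,g\rangle+o(1)\to\langle f,g\rangle.
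\]
By (\ref{a_f}), $d_ne^{2\ii\Theta_n}\wto a_f$. Next, let
$\eta\in C_c^\infty(-\infty,0)$ be real and $\varphi_n=t_n^{-1/2}\eta(\cdot/t_n)$.
Since $\varphi_n\wto0$, (\ref{low}) yields
\[
\int_0^\infty d_n(p)\eta(-p^2)\,2p\dd p=\langle v_n,\varphi_n\rangle
=\langle u_{0,n},\varphi_n\rangle+o(1)\to0.
\]
Thus $d_n\wto0$. By Proposition \ref{prop limit},
$\mu_{v_n,t_n}\pto\nu_{a_f,\beta}$. On the other hand, Propositions \ref{prop flow}
and \ref{prop continuity} give $\mu_{v_n,t_n}\sim\mu_{u_{0,n},1}\pto\mu_{u_0,1}$.
Hence
\begin{equation}
\nu_{a_f,\beta}\sim\mu_{u_0,1}.
\label{same measure}
\end{equation}

\emph{Step 2: no loss of norm.} By (\ref{same measure}), $u_0$ is the potential $q$
of Proposition \ref{prop recovery}. Therefore
\[
\Vert f\Vert\geq\Vert u_0\Vert=\lim\Vert u_{0,n}\Vert=\lim\Vert f_n\Vert,
\]
and $f_n\to f$ in norm.

\emph{Step 3: the phase.} Fix $P\geq1$. By Step 2 and (\ref{free}),
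\[
\limsup_{n\to\infty}\int_{-\infty}^{-t_nP^2}v_n^2\dd x\leq8\int_P^\infty|a_f|^2p\dd p.
\]
Also,
\[
|\theta_n(t_nP^2)-\theta_n(t_n)|\leq(2\log P)^{1/2}
\Vert u_{0,n}\Vert_{L^2(-\infty,-t_n)}\to0.
\]
We pass to the limit in (\ref{phase est}), using Proposition \ref{prop limit} and
continuity of $\Gamma_\ast$:
\begin{equation}
\left|\Delta_{a_f,\beta}(P)-e^{2\ii\alpha}\Gamma_\ast(u_0)\right|\lesssim
P^{-1/2}+\left(\int_P^\infty|a_f|^2p\dd p\right)^{1/2}.
\label{Delta est}
\end{equation}
By (\ref{same measure}) and (\ref{Delta est}), the rotated pair
$(a_+,\beta_+)=(e^{-2\ii\alpha}a_f,\beta-\alpha)$ satisfies (\ref{matching}). The
definition of $v_+$ says that $a_{v_+}=a_+$. So $v_+=R(-2\alpha)f$ by (\ref{a_f}),
and (\ref{joint}) follows from Step 2.
\end{proof}

\begin{theorem}
\label{thm on W}The map $\mathcal W:u_0\mapsto v_+$ preserves the norm, is
continuous, and maps $L^2$ onto $L^2$.
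\end{theorem}

\begin{proof}
The first claim follows from Theorem \ref{main thm} and conservation of
$\Vert v(t)\Vert$. If $u_{0,n}\to u_0$, choose $t_n\geq n$ so large that
$\Vert R(-\theta_n(t_n))f_n-\mathcal Wu_{0,n}\Vert<1/n$. Then (\ref{joint}) gives
$\mathcal Wu_{0,n}\to\mathcal Wu_0$.

Fix $f\in L^2$ and put $a=a_f$. For $\beta\in\R/\pi\mathbb Z$ let $q_\beta$ be the
potential of Proposition \ref{prop recovery}. We have
$\Vert q_\beta\Vert\leq\Vert f\Vert$, and $\nu_{a,\beta}$ is vaguely continuous in
$\beta$. By Propositions \ref{prop continuity} and \ref{prop uniqueness}, $q_\beta$ is
weakly continuous in $\beta$. Thus $\beta\mapsto\Gamma_\ast(q_\beta)$ is a continuous
map of $\R/\pi\mathbb Z$ to the unit circle. The homotopy $\Gamma_\ast(sq_\beta)$,
$0\leq s\leq1$, shows that its degree is zero.

By Lemma \ref{lemma Dirac}, $(a,\beta)$ is a rotation of the pair that appears in
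(\ref{Delta est}) when $u_0=q_\beta$. Hence
$\Delta_{a,\beta}(\infty)=\lim_{P\to\infty}\Delta_{a,\beta}(P)$ exists. The right-hand
side of (\ref{Delta est}) is invariant under rotations, so the convergence is
uniform in $\beta$. By (\ref{Y nonzero}), the degree of the map
\[
\beta\mapsto Y_{a,\beta}(p,z)\big/\overline{Y_{a,\beta}(p,z)}
\]
is the same for all $p>0$ and $\im z\geq0$. For $(p,z)=(1,0)$ this map is
$e^{2\ii\beta}$, which has degree one on $\R/\pi\mathbb Z$.

Consequently $\Delta_{a,\beta}(\infty)/\Gamma_\ast(q_\beta)$ has degree one and equals
$1$ for some $\beta$. For that $\beta$ the pair $(a,\beta)$ satisfies
(\ref{matching}) with $u_0=q_\beta$, and $\mathcal Wq_\beta=f$.
\end{proof}

\section{How cylindrical waves spread out\label{sect spread}}

We first determine when the phase in (\ref{main formula}) is needed.

\begin{corollary}
\label{cor on phase}Let $u_0\in L^2$. There is $f\in L^2$ with
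\[
\lim_{t\to\infty}\left\Vert t^{1/2}u(\cdot,t)-S(t)f\right\Vert=0
\]
if and only if the improper integral $\int_{-\infty}^{-1}|x|^{-1/2}u_0(x)\dd x$
converges. This is the case if $u_0\in L^2\cap L^r$ for some $1\leq r<2$, and it
fails on a dense $G_\delta$ subset of $L^2$.
\end{corollary}

\begin{proof}
We may assume $u_0\neq0$, so that $v_+\neq0$. By Theorem \ref{main thm}, such an $f$
exists exactly when $e^{\ii\theta(t)}$ has a limit. Since $\theta$ is continuous,
this means that $\theta(t)$ has a finite limit. The sufficient condition follows
from H\"older's inequality. The functional $u_0\mapsto\theta(t)$ has norm
$(\log t)^{1/2}$, so the last claim follows from the Banach-Steinhaus theorem.
\end{proof}

Every $L^2$ solution eventually spreads over distances of order $t$.

\begin{corollary}
\label{cor on solitons}Let $u_0\in L^2$ and $l(t)=o(t)$. Then
\[
\lim_{t\to\infty}\ \sup_{x_0\in\R}\ t\int_{|x-x_0|<l(t)}u(x,t)^2\dd x=0.
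\]
In particular, for any path $x_0(t)$ the rescaled profile
$t^{2/3}u(x_0(t)+t^{1/3}y,t)$ tends to zero in $L^2_{\mathrm{loc}}(\mathrm dy)$.
\end{corollary}

\begin{proof}
The set $\{R(\theta)v_+:\theta\in\R\}$ is compact, so (\ref{free}) holds uniformly on
it. By Theorem \ref{main thm} we may therefore replace $t^{1/2}u$ by
$D(t)R(\theta(t))v_+$. The square of this function is at most $t^{-1}h(x/t)$, where
\[
h(\xi)=4\left|a_+\left(\sqrt{-\xi}\right)\right|^2\ \text{ for }\xi<0,\qquad
h(\xi)=0\ \text{ for }\xi\geq0.
\]
Since $h\in L^1(\R)$, its integrals over intervals of length $2l(t)/t$ tend to zero
uniformly. For the last claim take $l(t)$ to be a constant multiple of $t^{1/3}$.
\end{proof}

\begin{remark}
Our argument uses compactness and gives no rate of convergence. Corollary
\ref{cor on solitons} is thus compatible with the long-lived solitary waves seen
in computations \cite{HRS}. We also make no claim that $\mathcal W$ is one-to-one.
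\end{remark}

\section{Appendix\label{appendix}}

Here we prove Lemma \ref{lemma psi}. Let $\Vert q\Vert\leq M$ and put
\[
A=\Ai(x-z),\qquad m_0=\partial_xA/A,\qquad\omega=(1+|x|+|z|)^{1/2}.
\]
We work on a half-line $x\geq X$ in one of two situations:
\begin{itemize}
\item[(I)] $X\geq X_0+2|z|$, where $X_0=X_0(M)$ is large;

\item[(II)] $X$ is bounded below by a fixed number, $z$ lies in a fixed closed
sector that meets $\R$ only at $0$, and $|z|$ is large.
\end{itemize}
In (II) the constants may also depend on the sector. In both cases $x-z$ stays in
a closed sector that avoids the negative axis, $|x-z|$ is comparable with
$\omega^2$, and $\omega_0=\inf_{x\geq X}\omega$ is as large as we wish. The
asymptotics of the Airy function give
\[
m_0=-\sqrt{x-z}+O(\omega^{-2}),\qquad\re m_0\leq-c\,\omega,\qquad
|\partial_zm_0|\lesssim\omega^{-1},
\]
with some $c>0$. All norms below are taken over $(X,\infty)$.

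If $\re n\leq-c\,\omega$, the equation $\partial_xr+nr=F$ has at most one bounded
solution. It is
\[
r(x)=-\int_x^\infty\exp\left(\int_x^sn\right)F(s)\dd s,
\]
and
\begin{equation}
\Vert\omega^{j+1}r\Vert_{L^2}+\Vert\omega^{j+1/2}r\Vert_{L^\infty}
\lesssim\Vert\omega^jF\Vert_{L^2},\qquad j=0,2.
\label{linear}
\end{equation}
Indeed, in the variable $\tau=\int\omega\dd x$ the function $|r|$ is dominated by the
convolution of $|F|/\omega$ with $e^{-c|\tau|}$. Since
$|\partial_\tau\log\omega|\leq\omega_0^{-3}$ is small, (\ref{linear}) follows from
Young's inequality.

The function $A\exp\int r$ solves $\LL_{q,1}f=zf$ if and only if
\begin{equation}
\partial_xr+2m_0r=q-r^2.
\label{Riccati}
\end{equation}
Let $|||r|||$ be the left-hand side of (\ref{linear}) with $j=0$. Since
$\Vert r_1r_2\Vert_{L^2}\leq\omega_0^{-3/2}|||r_1|||\,|||r_2|||$, the contraction
principle gives a solution $r(x,z)$ of (\ref{Riccati}) that is analytic in $z$, real
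for real $z$, and satisfies
\begin{equation}
|||r|||\lesssim\Vert q\Vert_{L^2(X,\infty)}.
\label{r}
\end{equation}
Any bounded solution of (\ref{Riccati}) makes $A\exp\int r$ square integrable at
$+\infty$. Hence the bounded solution is unique, does not depend on $X$, and equals
$m_+-m_0$. Differentiating (\ref{Riccati}) in $z$ we get
\[
\partial_x\partial_zr+2(m_0+r)\partial_zr=-2r\,\partial_zm_0.
\]
By (\ref{linear}) with $j=2$ and (\ref{r}),
\begin{equation}
\Vert\omega^3\partial_zr\Vert_{L^2}\lesssim\Vert q\Vert_{L^2(X,\infty)},\qquad
\int_X^\infty|\partial_zr|\dd x\lesssim\omega_0^{-2}\Vert q\Vert_{L^2(X,\infty)}.
\label{dz r}
\end{equation}

\emph{Existence.} Take a nontrivial real solution $\psi(\cdot,0)$ that is square
integrable at $+\infty$. For $x\geq X_0+2|z|$ put
\begin{equation}
\psi(x,z)=\Ai(x-z)\frac{\psi(x,0)}{\Ai(x)}
\exp\left(-\int_x^\infty\left[r(s,z)-r(s,0)\right]\dd s\right).
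\label{psi}
\end{equation}
By (\ref{dz r}), the integral converges absolutely and is $O(|z|/x)$. The
logarithmic derivative of (\ref{psi}) in $x$ is $m_0+r$, so (\ref{psi}) is a
solution. Its continuation to all $x$ is real entire in $z$ and satisfies
(\ref{normalization}).

\emph{Proof of} (a). Normalize by $\psi_n(X_0,0)=\psi(X_0,0)=1$. In situation (I),
for fixed $z$, the functions $r_n$ are uniformly bounded, and by (\ref{Riccati}) they
are bounded in $H^1_{\mathrm{loc}}$. Each locally uniform limit point is a bounded
solution of (\ref{Riccati}) with potential $q$. Hence $r_n\to r$ locally uniformly in
$x$. The tails of the integral in (\ref{psi}) are small uniformly in $n$. So $\psi_n$
and $\partial_x\psi_n$ converge at each point $x>X_0+2|z|$, locally uniformly in $z$ by
Vitali's theorem. By (W), the convergence is locally uniform on $\R\times\C$.

\emph{Proof of} (b). At $X=X_0+2|z|$, formulas (\ref{r}) and (\ref{psi}) show that
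$|\log(|\psi|+|\partial_x\psi|)|$ is at most a constant times $X^{3/2}$. By Gronwall's
inequality, the transfer matrix from $X$ to a fixed $x$ and its inverse are bounded
by $\exp(C_xX^2)$.

\emph{Proof of} (c). The second formula follows from $m_+=m_0+r$ and (\ref{r}) in
situation (II). For the first one, (\ref{psi}) gives
\[
\partial_z\log\frac{\psi(x,z)}{\Ai(x-z)}=-\int_x^\infty\partial_zr(s,z)\dd s
\]
for large $x$. For nonreal $z$ this holds for every $x$, with $r=m_+-m_0$, because
both sides have the same $x$-derivative. Split the integral at $s=|z|^{1/2}$ and
apply (\ref{dz r}) in situation (II) to the two parts. For large $|z|$ the integral is
at most a constant times
\[
|z|^{-5/4}+|z|^{-1}\Vert q\Vert_{L^2(|z|^{1/2},\infty)}=o\left(|z|^{-1}\right).
\]
Integration along the ray completes the proof.

\begin{thebibliography}{99}

\bibitem{Bennewitz}Bennewitz, C. A proof of the local Borg-Marchenko theorem.
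Comm. Math. Phys. 218 (2001), 131--132.

\bibitem{Bourgain}Bourgain, J. Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. II.
Geom. Funct. Anal. 3 (1993), 209--262.

\bibitem{dB}de Branges, L. Hilbert spaces of entire functions. Prentice-Hall,
Englewood Cliffs, NJ, 1968.

\bibitem{CD}Calogero, F.; Degasperis, A. Inverse spectral problem for the
one-dimensional Schr\"odinger equation with an additional linear potential. Lett.
Nuovo Cimento 23 (1978), 143--149; Solution by the spectral transform method of a
nonlinear evolution equation including as a special case the cylindrical KdV
equation. Ibid., 150--154.

\bibitem{CK}Christ, M.; Kiselev, A. Absolutely continuous spectrum of Stark
operators. Ark. Mat. 41 (2003), 1--33.

\bibitem{CGRT}Claeys, T.; Glesner, G.; Ruzza, G.; Tarricone, S. J\'anossy
densities and Darboux transformations for the Stark and cylindrical KdV equations.
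arXiv:2303.09848.

\bibitem{BO}Direct and inverse scattering for the Benjamin-Ono equation. Preprint,
arXiv:2612.41256.

\bibitem{Dodson}Dodson, B. Global well-posedness and scattering for the
defocusing, mass-critical generalized KdV equation. Ann. PDE 3 (2017), Paper No. 5.

\bibitem{Dollard}Dollard, J. D. Asymptotic convergence and the Coulomb
interaction. J. Math. Phys. 5 (1964), 729--738.

\bibitem{EKT}Eckhardt, J.; Kostenko, A.; Teschl, G. Spectral asymptotics for
canonical systems. J. Reine Angew. Math. 736 (2018), 285--315.

\bibitem{GZ}Gesztesy, F.; Zinchenko, M. On spectral theory for Schr\"odinger
operators with strongly singular potentials. Math. Nachr. 279 (2006), 1041--1082.

\bibitem{HT}Holmer, J.; Tzirakis, N. Asymptotically linear solutions in $H^1$ of
the 2-d defocusing nonlinear Schr\"odinger and Hartree equations. arXiv:0805.2925.

\bibitem{HPS}Hornick, J.; Pelinovsky, D. E.; Schneider, G. On the long-wave
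approximation of solitary waves in cylindrical coordinates. arXiv:2409.02793.

\bibitem{HRS}Hu, W.; Ren, J.; Stepanyants, Y. Solitary waves and their
interactions in the cylindrical Korteweg-de Vries equation. Symmetry 15 (2023), 413.

\bibitem{IS16}Its, A.; Sukhanov, V. A Riemann-Hilbert approach to the inverse
problem for the Stark operator on the line. Inverse Problems 32 (2016), 055003.

\bibitem{IS20}Its, A.; Sukhanov, V. Large time asymptotics for the cylindrical
Korteweg-de Vries equation. I. Nonlinearity 33 (2020), no. 10, 5215--5245.

\bibitem{IS25}Its, A.; Sukhanov, V. Large time asymptotics for the cylindrical
Korteweg-de Vries equation. II. Algebra i Analiz 37 (2025), no. 2, 60--88.

\bibitem{Johnson}Johnson, R. S. Water waves and Korteweg-de Vries equations.
J. Fluid Mech. 97 (1980), 701--719.

\bibitem{Kato}Kato, T. On the Cauchy problem for the (generalized) Korteweg-de
Vries equation. Studies in Applied Mathematics, Adv. Math. Suppl. Stud. 8,
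Academic Press, New York, 1983, 93--128.

\bibitem{KPV}Kenig, C. E.; Ponce, G.; Vega, L. A bilinear estimate with
applications to the KdV equation. J. Amer. Math. Soc. 9 (1996), 573--603.

\bibitem{KST}Kostenko, A.; Sakhnovich, A.; Teschl, G. Weyl-Titchmarsh theory for
Schr\"odinger operators with strongly singular potentials. Int. Math. Res. Not.
2012, 1699--1747.

\bibitem{MV}Maxon, S.; Viecelli, J. Cylindrical solitons. Phys. Fluids 17 (1974),
1614--1616.

\bibitem{NRT}Nachman, A.; Regev, I.; Tataru, D. A nonlinear Plancherel theorem
with applications to global well-posedness for the defocusing Davey-Stewartson
equation and to the inverse boundary value problem of Calder\'on. Invent. Math. 220
(2020), 395--451.

\bibitem{Rybkin}Rybkin, A. Trace formulas revisited and a new representation of
KdV solutions with short-range initial data. arXiv preprint, 2023.

\bibitem{Santini}Santini, P. M. Asymptotic behaviour (in $t$) of solutions of the
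cylindrical KdV equation. I. Nuovo Cimento A 54 (1979), 241--258; II. Ibid. 57
(1980), 387--396.

\end{thebibliography}
\end{document}
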